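\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Or}{\mathrm{or}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{Scissors Congruence and the Homology of General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goncharov conjectured that the Dehn invariant of non-Euclidean polytopes over an algebraically closed field computes the algebraic $K$-theory of that field. In characteristic zero and in every dimension, we prove that the Lie coalgebra of these polytopes is isomorphic to the one which Kupers, Rudenko and Sierra extract from the homology of general linear groups. As an application we compute the cohomology of the Dehn complex in dimension five in terms of $K$-theory.
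\end{abstract}

\section{Introduction}

Suppose that two spherical or hyperbolic polytopes have the same Dehn invariant. What can prevent us from cutting one into pieces that reassemble to the other? In dimension three the work of Dupont, Parry and Sah locates the remaining obstruction in $K_3(\C)$; see \cite{Du}. Does algebraic $K$-theory play the same role in higher dimensions?

Goncharov \cite{G99,G04} made this precise by working over an algebraically closed field $F$. Throughout this paper $F$ has characteristic zero, and all abelian groups are tensored with $\Q$. Let $\cS_m(F)$ be the scissors congruence group of simplices in a projective $(2m-1)$-space equipped with a smooth quadric. Both spherical and hyperbolic polytopes give elements of $\cS_m(\C)$. The sum $\cS=\bigoplus_m\cS_m(F)$ is a commutative Hopf algebra whose coproduct is the Dehn invariant, so its indecomposables form a Lie coalgebra $\cQ(F)$. The \textsl{Dehn complex} $\mathcal D_m(F)$ is the weight $m$ part of the cobar complex of $\cS$. It lies in degrees $1,\dots,m$, and its first cohomology is the kernel of the Dehn invariant. Goncharov's conjecture is that
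\begin{equation}\label{eq:conj}
H^i\mathcal D_m(F)\cong K_{2m-i}^{(m)}(F),
\end{equation}
where the superscript denotes the weight $m$ eigenspace of the Adams operations.

The two sides of \eqref{eq:conj} come from different groups. Scissors congruence is built from orthogonal groups, and this remains so for its $K$-theoretic refinements \cite{Z,KKMMW}. Campbell and Zakharevich \cite{CZ} related the Dehn complex to the twisted homology of orthogonal groups, and suggested that this is a more likely description of it than one using general linear groups. The $K$-theory of $F$, however, is built from the groups $\GL_n(F)$. Following the work of Galatius, Kupers and Randal-Williams \cite{GKRW}, Kupers, Rudenko and Sierra \cite{KRS} used these groups to define a second Lie coalgebra
$$\cG(F)=\bigoplus_{n\geq1}H^{E_\infty}_{n,2n-1}\Big(\coprod_k B\GL_k(F);\Q\Big).$$
They gave it a presentation and related it to polylogarithms and to $K$-theory. Our main result is that the two Lie coalgebras are the same.

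\begin{theorem}\label{thm:main}
The hyperbolic functor $W\mapsto W\oplus W^*$ induces an isomorphism of graded Lie coalgebras $\cG(F)\cong\cQ(F)$. Consequently, for every $m$ the Dehn complex $\mathcal D_m(F)$ is quasi-isomorphic to the weight $m$ part of the Chevalley--Eilenberg complex of $\cG(F)$.
\end{theorem}

Thus \eqref{eq:conj} is equivalent, in every weight, to a statement about general linear groups alone. In weight two both Lie coalgebras give the pre-Bloch group, and the theorem is known. In higher weight the closest earlier result we know is Rudenko's formula \cite{Ru} for the volume of an orthoscheme in terms of multiple polylogarithms, which can be viewed as an analytic counterpart of surjectivity.

In weight three we can go on to $K$-theory, by the rank filtration method which \cite{KRS} applies to $\cG$.

\begin{theorem}\label{thm:five}
The Dehn complex of five-dimensional polytopes over $F$ has cohomology
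$$H^1\cong K_5^{(3)}(F)\big/F^\times\!\cdot K_4^{(2)}(F),\qquad H^2\cong K_4^{(3)}(F),\qquad H^3\cong K_3^{(3)}(F).$$
\end{theorem}

The Beilinson--Soul\'e conjecture predicts that $K_4^{(2)}(F)=0$. This term cannot be avoided: for $F=\C$ the resulting map $K_5^{(3)}(\C)\to H^1$ is an isomorphism exactly when $K_4^{(2)}(\C)=0$. We do not prove \eqref{eq:conj} in higher weights. Nor do we prove that the real scissors congruence groups inject into $\cS_m(\C)$.

The idea of the proof is to regard quadratic spaces as the fixed points of duality on vector spaces, and to form a double bar construction along two copies of the sign representation. Its indecomposables measure the failure of $\cG\to\cQ$ to be an isomorphism. Its homology is that of the orthogonal group with coefficients in a twisted tensor square of the Steinberg module. Both injectivity and surjectivity then follow from the vanishing of one group of coinvariants. The use of the tensor square comes from \cite{GKRW}, and the equivariant bar construction is of the kind introduced in \cite{Sh}.

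Section 2 sets up the algebras we use, and Section 3 finds $\cQ$ inside one of them. Section 4 deduces Theorem \ref{thm:main} from three propositions. Section 5 treats dimension five and real polytopes. The three propositions are proved in Section 6.

\section{Algebraic Preliminaries}

\subsection{Indecomposables}

An \textsl{algebra} will be an $E_\infty$-algebra $A=\bigoplus_{m\ge0}A_m$ in rational chain complexes, graded by a \textsl{weight} $m$, with $A_0=\Q$. It has a minimal model: a free graded-commutative algebra on a bigraded vector space $LA=\bigoplus L_{m,d}A$, with decomposable differential. The space $LA$ is the homology of the derived indecomposables of $A$, also called its $E_\infty$-homology. The quadratic part of the differential gives it a Lie cobracket. We use three standard properties.

\begin{itemize}
\item[(L1)] Derived indecomposables take tensor products to direct sums and commute with geometric realizations.
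\item[(L2)] The homology of the bar construction $BA$ is a Hopf algebra. It is free as a graded-commutative algebra, and its indecomposables are $LA$ shifted up by one degree. The coproduct induces the cobracket, up to sign. Every indecomposable of $H_*(B^2A)$ is represented by the suspension of a class in $H_*(BA)$.
\item[(L3)] If $H_d(A_m)=0$ whenever $m\geq1$ and $d\le 2m$, then $L_{m,d}A=0$ in the same range.
\end{itemize}
For (L3), note that a generator of least weight in this range is a cycle for degree reasons, and is not a boundary by minimality.

\subsection{Graded quadratic spaces}

A \textsl{quadratic space} is an $F$-vector space with a nondegenerate symmetric bilinear form. Let $V$ be one of dimension $2m$. There are two elements $\pm\omega\in\Lambda^{2m}V$ with $\langle\omega,\omega\rangle=(-1)^m$. Let $\Or(V)$ be the rational line they span, subject to $[-\omega]=-[\omega]$. The group $O(V)$ acts on it by the determinant. Since our dimensions are even, $\Or$ is a symmetric monoidal functor for orthogonal sum.

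\begin{definition}
Let $S$ be a finite pointed set with a pointed involution $s\mapsto\bar s$. An \textsl{$S$-grading} of $V$ is a decomposition $V=\bigoplus_{s\ne *}V_s$ such that $V_s\perp V_{s'}$ unless $s'=\bar s$, and such that $V_s$ has even dimension if $s=\bar s$. Let $\mathrm{Gr}_S(V)$ be the set of $S$-gradings. With $\dim V=2m$, put
$$T(S)_m=C_*\big(O(V);\Q[\mathrm{Gr}_S(V)]\otimes\Or(V)\big).$$
\end{definition}

Orthogonal sum makes $\Q[\mathrm{Gr}_S(-)]$ a commutative monoid for the convolution product on functors from the groupoid of even-dimensional quadratic spaces to rational vector spaces. Convolution is exact, and taking chains with a twist by $\Or$ is symmetric monoidal. Hence $T(S)$ is an algebra.

An equivariant pointed map $S\to S'$ acts on a grading by adding together the summands with the same image. If a nonzero summand goes to the basepoint, the result is defined to be zero. In this way $T$ is a functor, and it takes wedges to tensor products. For a pointed simplicial set $X$ with involution, finite in each degree, we write $T(X)$ for the realization of $T(X_\bullet)$.

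A single fixed point and a single free orbit give, respectively, the algebras
$$\bT=\bigoplus_m C_*(O_{2m}(F);\Or)\qquad\text{and}\qquad\bR=\bigoplus_m C_*(\GL_m(F);\Q).$$
Indeed, a grading by a free orbit is a decomposition $V=W\oplus W^*$, and dual bases give the canonical orientation $e_1\wedge f_1\wedge\dots\wedge e_m\wedge f_m$. The map from the free orbit to the fixed point induces $\hyp\colon\bR\to\bT$. Exchanging $W$ and $W^*$ multiplies the orientation by $(-1)^m$. So the involution of the free orbit induces $\iota=(-1)^m\tau$ on $\bR_m$, where $\tau$ is duality. We have $\hyp\circ\iota\simeq\hyp$.

\begin{definition}[\cite{KRS}]
Put $\cG_m=L_{m,2m-1}\bR$. The cobracket $\delta$ of $\cG$ is the component of the cobracket of $L\bR$ in which both factors lie in $\cG$.
\end{definition}

\section{Scissors Congruence over a Field}

Call a finite family of lines in $V$ \textsl{admissible} if every subfamily spans a nondegenerate subspace. The following is the definition in \cite[\S3.3]{G04}, with each hyperplane replaced by its normal line.

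\begin{definition}
Let $\dim V=n=2m$. Let $\St^{nd}(V)$ be generated by skew-symmetric symbols $[v_1,\dots,v_n]$ of admissible families of lines. A symbol is zero if its lines are dependent, and $\sum_i(-1)^i[v_0,\dots,\hat v_i,\dots,v_n]=0$ for every admissible family of $n+1$ lines. Then
$$\cS_m=\big(\St^{nd}(V)\otimes\Or(V)\big)_{O(V)}.$$
The product is concatenation of symbols in an orthogonal sum. The Dehn invariant is
$$[v_1,\dots,v_n]\longmapsto\sum_{|I|\text{ even}}\pm[v_I]\otimes[\bar v_{I^c}],$$
where the bar is projection to $\langle v_I\rangle^\perp$, the sign is that of the shuffle $(I,I^c)$, and the orientations of the two factors multiply to that of $V$.
\end{definition}

The next statement is a form of the description of the Dehn invariant in \cite{CZ,KKMMW}.

\begin{proposition}\label{prop:dehn}
We have $L_{m,d}\bT=0$ for $d<2m-1$, and $\bigoplus_m L_{m,2m-1}\bT\cong\cQ$ as Lie coalgebras.
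\end{proposition}

\begin{proof}
In weight $m$, the bar construction $B\bT$ is the twisted group homology of the complex which in degree $k$ is spanned by flags $0\subsetneq V_1\subsetneq\dots\subsetneq V_k=V$ of even-dimensional nondegenerate subspaces. We may also allow odd dimensions. Indeed, a flag with an odd-dimensional graded piece has a central element of determinant $-1$ in its stabilizer, so it contributes no homology. Up to a shift by one, the enlarged complex is the chain complex of the poset of nonzero nondegenerate subspaces, relative to the proper ones.

For a nonzero nondegenerate $U$, the simplicial complex of admissible sets of lines in $U$ is contractible, because any finite subcomplex can be coned off by a general line. By Quillen's Theorem A, applied to the map taking a simplex to its span, our relative complex is equivalent to the complex of admissible sets in $V$ relative to those which do not span. The latter has no cells below dimension $n-1$, and the poset has none above it. So the complex of flags has homology $\St^{nd}(V)$, concentrated in degree $n$. The symbol $[v_1,\dots,v_n]$ corresponds to the alternating sum of the $n!$ flags spanned by its lines.

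It follows that $H_d(B\bT)_m$ is zero for $d<2m$ and is $\cS_m$ for $d=2m$. On these sums of flags the shuffle product is concatenation, and the deconcatenation coproduct is the Dehn invariant. Now apply (L2).
\end{proof}

\section{The Comparison}

Let $S^{\sgn}$ be the simplicial circle made of two edges from a vertex $0$ to the basepoint, with the involution exchanging them. Its $k$-simplices are $\{-k,\dots,k\}\cup\{*\}$. Put $X=S^{\sgn}\wedge S^{\sgn}$. This is the one-point compactification of the plane, with the involution $x\mapsto-x$.

For a quadratic space $V$ of dimension $2m$, the poset of nonzero isotropic subspaces has reduced homology only in degree $m-1$, by the Solomon--Tits theorem. We write $\St(V)$ for this homology. For a vector space $W$ with no form, $\St(W)$ is the usual Steinberg module.

\begin{proposition}\label{prop:flags}
For $\dim V=2m$ and $\dim W=n$ there are isomorphisms
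\begin{align*}
H_d(T(X)_m)&\cong H_{d-2m}\big(O(V);\St(V)\otimes\St(V)\otimes\Or(V)\big),\\
H_d(B^2\bR)_n&\cong H_{d-2n}\big(\GL(W);\St(W)\otimes\St(W)\big).
\end{align*}
\end{proposition}

\begin{proposition}\label{prop:vanish}
If $m\geq1$, then $\big(\St(V)\otimes\St(V)\otimes\Or(V)\big)_{O(V)}=0$.
\end{proposition}

\begin{proposition}\label{prop:dual}
Duality acts on $\cG_n$ by $(-1)^n$.
\end{proposition}

The second isomorphism of Proposition \ref{prop:flags} is from \cite{GKRW}. Proposition \ref{prop:dual} concerns only the Lie coalgebra of \cite{KRS}. We claim no priority for it, and prove it to keep the argument self-contained. We postpone all three proofs to Section 6, and first show how they give the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:flags} and \ref{prop:vanish}, the algebra $T(X)$ satisfies the hypothesis of (L3). Hence
\begin{equation}\label{eq:zero}
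L_{m,d}T(X)=0\qquad\text{for }d\le2m.
\end{equation}

Fix $m\geq1$, and write $R_q=L_{m,q}\bR$ and $T_q=L_{m,q}\bT$. By (L1) there is a spectral sequence converging to $L_{m,p+q}T(X)$, in which $E^2_{p,q}$ is the $p$-th homology of the simplicial vector space $L_{m,q}T(X_\bullet)$. The functor $L_{m,q}T(-)$ takes wedges to sums. So this is the reduced Bredon homology of $X$ with coefficients in the system $R_q\to T_q$, and we may compute it with any equivariant cell structure.

Away from the basepoint, take the origin, two opposite rays and two half-planes as cells. The cellular complex is
$$T_q\xleftarrow{\ \hyp\ }R_q\xleftarrow{\ 1-\iota\ }R_q.$$
If $R_q^+$ denotes the invariants of $\iota$, the nonzero columns are therefore
$$E^2_{0,q}=\operatorname{coker}(R_q^+\to T_q),\qquad E^2_{1,q}=\ker(R_q^+\to T_q),\qquad E^2_{2,q}=R_q^+.$$
No differential meets the middle column. By \eqref{eq:zero}, the map $R_q^+\to T_q$ is thus injective for $q\le2m-1$. Since $T_{2m-2}=0$ by Proposition \ref{prop:dehn}, we get $R^+_{2m-2}=0$. Then no differential hits $E^2_{0,2m-1}$, which must also vanish by \eqref{eq:zero}.

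So $R^+_{2m-1}\to T_{2m-1}$ is an isomorphism. Its source is all of $\cG_m$ by Proposition \ref{prop:dual}, and its target is $\cQ_m$ by Proposition \ref{prop:dehn}.

The map $L\bR\to L\bT$ preserves cobrackets. For $x\in\cG_m$, any term of the full cobracket of $x$ which is not part of $\delta x$ has a factor in a bidegree $(i,d)$ with $d<2i-1$. Such a factor maps to zero in $L\bT$. Hence $\cG\to\cQ$ is a map of Lie coalgebras. Finally, the cobar complex of a connected commutative Hopf algebra over $\Q$ is quasi-isomorphic to the Chevalley--Eilenberg complex of its indecomposables.
\end{proof}

\section{Examples}

\subsection{Dimension five}

Write $L_{n,d}=L_{n,d}\bR$ and $K_d=K_d(F)$. We have $L_{1,d}=\Lambda^dF^\times$. Let $\sigma$ be the generator of $L_{1,0}$. We use the following results.
\begin{itemize}
\item If $n\geq2$ and $d<2n-1$, then $L_{n,d}=0$ \cite{GKRW}.
\item There is a rank spectral sequence $E^1_{n,d}=L_{n,d}\Rightarrow K_d$, with $d^r$ of bidegree $(-r,-1)$ \cite{Ro,GKRW}. It is obtained by linearizing a minimal model of $\bR$ at $\sigma=1$, so $d^1x$ is the coefficient of $\sigma$ in the quadratic part of the differential of $x$. Duality acts on it, and tensoring with lines makes it a spectral sequence of $\Lambda^*F^\times$-modules.
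\item Duality acts on $K_d^{(j)}$ by $(-1)^j$. For $d\ge2$ this group is zero unless $2\le j\le d$, and $K_d^{(d)}$ is Milnor $K$-theory \cite{So}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:five}]
By Theorem \ref{thm:main} we must compute the cohomology of
\begin{equation}\label{eq:three}
\cG_3\longrightarrow\cG_2\otimes F^\times\longrightarrow\Lambda^3F^\times .
\end{equation}
In this proof a superscript $\pm$ denotes an eigenspace of $\tau$.

The group $L_{2,*}$ is the homology of $\GL_2(F)$ relative to the monomial matrices. Projection and determinant give a surjection $\GL_2(F)\to\PGL_2(F)\times F^\times$ with finite kernel. Hence $L_{2,*}=P_*\otimes\Lambda^*F^\times$, where $P_*$ is the corresponding relative homology of $\PGL_2(F)$. Here $P_d=0$ for $d<3$ and $P_3=\cG_2$. Up to conjugation by a monomial matrix, duality is $g\mapsto g/\det g$. It therefore fixes $P_*$ and inverts $F^\times$. So the $(-1)$-eigenspace of the $E^1$-page is zero in degree $2$, and in degrees $3$, $4$ and $5$ it is
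$$\Lambda^3F^\times,\qquad \cG_2\otimes F^\times,\qquad \Lambda^5F^\times\oplus(P_4\otimes F^\times)\oplus\cG_3.$$

We next identify $d^1$. The determinant gives an algebra map $\bR\to\bR\otimes\Lambda^*F^\times$. Its linear term induces a coderivation $D\colon L_{n,d}\to L_{n,d-1}\otimes F^\times$. We have $D(a)=\sigma\otimes a$ for $a\in L_{1,1}$, and $D$ vanishes on $\sigma$, $\cG_2$ and $\cG_3$ for degree reasons. If $x$ lies in $\cG_2$ or $\cG_3$, its full cobracket is $\sigma\cdot d^1x+\delta x$. Applying $D$ gives $D(d^1x)=\pm\delta x$.

On $L_{2,4}^-$ the map $D$ is an isomorphism onto $\cG_2\otimes F^\times$, and on $\Lambda^2F^\times$ it is antisymmetrization. Also $d^1(z\cdot a)=\pm d^1z\wedge a$ for $z\in\cG_2$ and $a\in F^\times$. Thus $\cG_3\to L_{2,4}^-\to L_{1,3}$ is the complex \eqref{eq:three}, up to nonzero scalars on its maps.

No other differential involves these three groups, since $L_{1,4}^-=0$ and $L_{3,4}=L_{4,6}=0$. Hence $H^3=K_3^-=K_3^{(3)}$ and $H^2=K_4^-=K_4^{(3)}$. Likewise $H^1$ is the quotient of $K_5^-$ by its part of rank at most two.

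That part is $F^\times\cdot K_4^+$. Indeed, $L_{1,5}=F^\times\cdot L_{1,4}$ and $L_{2,5}^-=F^\times\cdot L_{2,4}^+$. Every class in $L_{2,4}^+$ survives to $K_4^+$ because $L_{1,3}^+=0$, and all of $K_4$ has rank at most two. Finally, $K_5^-=K_5^{(3)}\oplus K_5^{(5)}$, $K_4^+=K_4^{(2)}\oplus K_4^{(4)}$ and $K_5^{(5)}=F^\times\cdot K_4^{(4)}$.
\end{proof}

Suppose that $x\in K_4^{(2)}(\C)$ is nonzero. It comes from a finitely generated subfield $E$. If $t\in\C$ is transcendental over $E$, then $t\cdot x\in K_5(E(t))$ has a nonzero residue. Rational $K$-theory injects under field extensions, so $t\cdot x\neq0$ in $K_5(\C)$. This proves the remark following Theorem \ref{thm:five}.

\subsection{Spherical and hyperbolic polytopes}

Complexification takes a simplex in $S^{2m-1}$ or $H^{2m-1}$ to an admissible simplex over $\C$, compatibly with Dehn invariants \cite{G99}. By Theorem \ref{thm:main}, every such polytope therefore has a scissors congruence invariant in $\cG_m(\C)$. By Theorem \ref{thm:five}, the difference of two five-dimensional polytopes with equal Dehn invariants has an invariant in $K_5^{(3)}(\C)/\C^\times\!\cdot K_4^{(2)}(\C)$. This invariant vanishes if and only if the two polytopes have the same class in $\cS_3(\C)$.

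\section{Proofs of Propositions \ref{prop:flags}, \ref{prop:vanish} and \ref{prop:dual}}

\subsection{Pairs of flags}

The argument uses the method of Nesterenko and Suslin \cite{NS} for discarding unipotent radicals.

\begin{proof}[Proof of Proposition \ref{prop:flags}]
Regard $X$ as a bisimplicial set. A grading in bidegree $(k,l)$ is a decomposition $V=\bigoplus V_{a,b}$ with $|a|\le k$ and $|b|\le l$, in which $V_{a,b}$ is dual to $V_{-a,-b}$. It determines two isotropic flags, possibly with repeated terms:
$$\Big(\bigoplus_{a\geq i}V_{a,b}\Big)_{1\le i\le k}\qquad\text{and}\qquad\Big(\bigoplus_{b\geq j}V_{a,b}\Big)_{1\le j\le l}.$$
This is an equivariant bisimplicial map. Its target is the tensor square of a simplicial vector space whose normalization is the augmented chain complex of the poset of nonzero isotropic subspaces, shifted by one. So the target has homology $\St(V)\otimes\St(V)$, concentrated in degree $2m$. It suffices to show that in each bidegree the map is an isomorphism on $H_*(O(V);-\otimes\Or)$.

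Any two isotropic flags are adapted to a common hyperbolic basis, so every pair comes from a grading. The pair determines the dimensions of the $V_{a,b}$, and these determine the grading up to isometry. Hence the map is a bijection on orbits.

Let $\Lambda$ be the stabilizer of a grading. The stabilizer of its pair of flags is $U\rtimes\Lambda$, where $U$ is the unipotent group of isometries $g$ such that $g-1$ maps $V_{a,b}$ into the sum of the $V_{a',b'}$ with $a'\ge a$, $b'\geq b$ and $(a',b')\ne(a,b)$. Let $t$ act on $V_{a,b}$ by $2^{a+b}$. It is central in $\Lambda$ and has determinant one. The group $U$ has a finite central series whose quotients are rational vector spaces on which $t$ acts by positive powers of $2$. So $t-1$ is invertible on $H_q(U;\Q)$ for $q>0$. Since a central element acts trivially on group homology, $H_*(\Lambda;H_q(U)\otimes\Or)=0$ for $q>0$. The two stabilizers thus have the same twisted homology, and Shapiro's lemma finishes the proof.

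For $B^2\bR$ the same argument applies to decompositions $W=\bigoplus W_{a,b}$, with $1\le a\le k$ and $1\le b\le l$, and to the two flags of $W$ which they determine.
\end{proof}

\subsection{Odd bilinear forms}

Let $\dim V=2m\geq2$. A \textsl{chamber} is a complete isotropic flag $C=(L_1\subset\dots\subset L_m)$. We regard a cycle $y\in\St(V)$ as a finitely supported function on chambers. For an isotropic line $e$, the values of $y$ on the chambers with $L_1=e$ form its \textsl{component} $y_e\in\St(e^\perp/e)$. We put $\St(0)=\Q$, and use the same letter for a vector and the line it spans.

Suppose that $e$ and $f$ are isotropic vectors with $\langle e,f\rangle=1$, and put $V'=\{e,f\}^\perp$. For a chamber $C'=(L'_i)$ of $V'$ and $u\in\{e,f\}$, let
$$C'(u,j)=(L'_1\subset\dots\subset L'_{j-1}\subset L'_{j-1}+u\subset\dots\subset L'_{m-1}+u).$$
For $z\in\St(V')$ define the join
$$[e,f]*z=\sum_{C'}\sum_{j=1}^m(-1)^{j-1}z(C')\big(C'(e,j)-C'(f,j)\big)\in\St(V).$$
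Its component at $e$ is $z$, its component at $f$ is $-z$, and all its other nonzero components are at lines in $V'$.

For $v\in V'$ let $E_v$ be the isometry which fixes $e$, sends $f$ to $f+v-\frac12\langle v,v\rangle e$, and sends $w\in V'$ to $w-\langle w,v\rangle e$. These isometries have determinant one. They form a group acting simply transitively on the isotropic lines not orthogonal to $e$.

\begin{lemma}\label{lem:span}
\begin{enumerate}
\item $\St(V)$ is spanned by the cycles $E_v([e,f]*z)$, for fixed $e$ and $f$.
\item Let $r$ be the reflection in a non-isotropic vector $x$. The $(-1)$-eigenspace of $r$ on $\St(V)$ is spanned by the cycles $[e,f]*z$ in which $r$ exchanges the lines $e$ and $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that for any $x\ne0$ a cycle is determined by its components at the lines not orthogonal to $x$. If these vanish, the cycle lies in the subposet obtained by deleting those lines. The map $L\mapsto L\cap x^\perp$ is a deformation retraction of this subposet onto the poset of isotropic subspaces of $x^\perp$. The latter has dimension $m-2$ if $x$ is not isotropic. It is contractible, by $L\subset L+x\supset x$, if $x$ is isotropic. In both cases there is no nonzero cycle in the top degree $m-1$.

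For (1) take $x=e$. The cycle $E_v([e,f]*z)$ has only one component at a line not orthogonal to $e$, namely at $E_vf$, and that component is arbitrary.

For (2), let $e$ be isotropic and not orthogonal to $x$, and let $f$ span $re$. Then $e$ and $f$ span a hyperbolic plane containing $x$, so $V'\subset x^\perp$. Thus $[e,f]*z$ is anti-invariant, and its only components at lines not orthogonal to $x$ are at $e$ and $f$. Given an anti-invariant cycle, subtract such joins to cancel one component in each pair $\{e,re\}$. The other component cancels by anti-invariance.
\end{proof}

Call a bilinear form $\beta$ on $\St(V)$ \textsl{odd at $x\in V$} if $\beta(gy,gy')=\det(g)\beta(y,y')$ for all $g\in O(V)$ fixing $x$. Proposition \ref{prop:vanish} says that there is no nonzero form which is odd at $0$. To run an induction we classify odd forms at every $x$.

The Lagrangian subspaces of $V$ fall into two families, which are exchanged by isometries of determinant $-1$. Label them by $\epsilon=\pm1$, and put
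$$\gamma_x(y,y')=\sum_{C:\ x\in L_m}\epsilon(L_m)\,y(C)\,y'(C).$$
Then $\gamma_{gx}(gy,gy')=\det(g)\gamma_x(y,y')$, so $\gamma_x$ is odd at $x$. It is zero if $x$ is not isotropic. A flag $L_1\subset\dots\subset L_{m-1}$ lies in exactly two chambers. These have opposite $\epsilon$, and a cycle takes opposite values on them. So the terms with $x\in L_{m-1}$ cancel, and in particular $\gamma_0=0$.

\begin{lemma}\label{lem:odd}
Every form which is odd at $x$ is a multiple of $\gamma_x$.
\end{lemma}

\begin{proof}
We use induction on $m$. If $m=1$, then $\St(V)$ is a line. When $x$ is a nonzero isotropic vector, $\gamma_x\ne0$. Otherwise a reflection fixes $x$, and every odd form is zero.

Let $m\geq2$, and let $e,f,V'$ be as above. Label the Lagrangians $L'$ of $V'$ by $\epsilon(L'+e)$. For a form $\beta$ on $\St(V)$ and $v\in V'$, put
$$\beta^v(z,z')=\beta\big([e,f]*z,\ E_v([e,f]*z')\big).$$
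We claim that $(\gamma_e)^v=\gamma_v$. Only chambers with $e\in L_m\setminus L_{m-1}$ contribute to $\gamma_e$. For the two arguments these are the chambers $C'(e,m)$ and $E_vC''(e,m)$, respectively. They coincide exactly when $C'=E_vC''$. This happens when $C'=C''$ and the Lagrangian of $C'$ is orthogonal to $v$, that is, contains $v$. The claim follows.

Now suppose that $\beta$ is odd at some vector in the plane spanned by $e$ and $f$. For $g\in O(V')$ we have $\beta^{gv}(gz,gz')=\det(g)\beta^v(z,z')$. So $\beta^v$ is odd at $v$, and by induction it is a multiple of $\gamma_v$. The nonzero isotropic vectors of $V'$ form one orbit, and $\gamma_v=0$ for all other $v$. Hence there is a single constant $c$ with $\beta^v=c\gamma_v$ for all $v$. By Lemma \ref{lem:span}(1),
\begin{equation}\label{eq:c}
\beta(y,-)=c\,\gamma_e(y,-)\qquad\text{for all }y=[e,f]*z.
\end{equation}

If $x$ is nonzero and isotropic, take $e=x$. Both $\beta$ and $\gamma_e$ are invariant under the $E_v$, so \eqref{eq:c} and Lemma \ref{lem:span}(1) give $\beta=c\gamma_e$.

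Suppose that $x$ is not isotropic, with reflection $r$. The isometry $-r$ fixes $x$, has determinant $-1$, and acts on $\St(V)$ as $r$ does. Hence $\beta(ry,ry')=-\beta(y,y')$. Let $y=[e,f]*z$ be as in Lemma \ref{lem:span}(2). Since $ry=-y$, we have
$$\beta(y,ry')=\beta(y,y')\qquad\text{and}\qquad\gamma_e(y,ry')=\gamma_f(y,y').$$
The Lagrangian of each chamber of $y$ contains exactly one of $e$ and $f$. Therefore
$$\gamma_e(y,-)+\gamma_f(y,-)=\gamma_0(y,-)=0.$$
So the left side of \eqref{eq:c} is invariant under $r$ and the right side is anti-invariant. Both must vanish.

Thus $\beta$ is zero when its first argument is anti-invariant. Applying this to the transposed form gives the same for the second argument. When both arguments are invariant, $\beta(ry,ry')=-\beta(y,y')$ shows that it is zero too. Hence $\beta=0$.

Finally, a form which is odd at $0$ is odd at every non-isotropic vector, and so is zero.
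\end{proof}

The case $x=0$ is Proposition \ref{prop:vanish}. The induction is modeled on the computation of the coinvariants of $\St\otimes\St$ for $\GL_n$ in \cite{GKRW}, where there is no analog of the non-isotropic case.

\subsection{Duality}

Let $\dim W=n$, $G=\GL(W)$ and $M=M(W)=\St(W)\otimes\St(W)$. By Proposition \ref{prop:flags} and (L2), $\cG_n$ is the quotient of $H_1(G;M)$ by products. Products are induced, up to sign, by the joins $*\colon\St(W_1)\otimes\St(W_2)\to\St(W_1\oplus W_2)$.

We write $[a]=[a_1,\dots,a_n]$ for the apartment of a tuple of nonzero vectors. It is zero if they are dependent, and the alternating sum of the faces of any $(n+1)$-tuple vanishes. Taking annihilators of flags identifies $M$ with $\St(W)\otimes\St(W^*)$.

Let $s$ be the automorphism of $B^2\bR$ which combines duality with the reflection $(x,y)\mapsto(-y,-x)$ of the two bar coordinates. The reflection has degree $-1$, so $s$ acts on $\cG_n$ by $-\tau$. It takes a pair of flags to their annihilators, in the opposite order. The signs from reversing the two flags cancel, and exchanging two factors of degree $n$ contributes $(-1)^n$. Thus $s$ is induced by
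$$\St(W)\otimes\St(W^*)\longrightarrow\St(W^*)\otimes\St(W),\qquad y\otimes y'\longmapsto(-1)^ny'\otimes y.$$

Let $Y$ be the disjoint union of $W\setminus0$ and $W^*\setminus0$, and let $Z$ be the kernel of the augmentation $\Q[Y]\to\Q$. The connecting homomorphism
$$\partial\colon H_1(G;M)\longrightarrow(Z\otimes M)_G$$
commutes with $s$.

\begin{lemma}\label{lem:kernel}
The kernel of $\partial$ consists of sums of products.
\end{lemma}

\begin{proof}
The kernel is spanned by the images of $H_1(P;M)$, where $P$ is the stabilizer of a nonzero vector or covector. We show by induction that $H_1(P;M)$ is spanned by classes $\xi*y$, where $W=W_1\oplus W_2$, $\GL(W_1)\subset P$, $\xi\in H_1(\GL(W_1);M(W_1))$ and $y\in M(W_2)$. Note that $W_2\ne0$ in such a class. For $n=1$ the group $P$ is trivial. By duality we may assume that $P$ stabilizes a vector $v$.

We have $\St(W)=\bigoplus_H[v]*\St(H)$, where $H$ runs over the hyperplanes not containing $v$ \cite{Re}. So $M$ is a sum over pairs $(H,H')$, and there are two $P$-orbits of pairs. The orbit with $H=H'$ contributes $H_1(\GL(H);M(H))$, and its classes have the required form.

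In the other orbit $H'$ is the image of a map $u(x)=x+\eta(x)v$, with $0\neq\eta\in H^*$. This orbit contributes the homology of the stabilizer of $\eta$ in $\GL(H)$, with coefficients in $M(H)$. By induction it is spanned by classes $\xi*y$ for decompositions $H=W_1\oplus W_2$ such that $\GL(W_1)$ fixes $\eta$. Then $\eta$ vanishes on $W_1$. So $u$ is the identity on $W_1$ and maps $W_2$ into $W_2\oplus Fv$. The corresponding class for $W$ is therefore $\xi*y'$ with $y'\in M(W_2\oplus Fv)$.
\end{proof}

Call $[a]\otimes[\alpha]\in\St(W)\otimes\St(W^*)$ a \textsl{generic pair} if all minors of the matrix $(\alpha_j(a_i))$ are nonzero. Let $M^{gen}\subset M$ be the span of the generic pairs.

\begin{lemma}\label{lem:generic}
The map $H_1(G;M^{gen})\to\cG_n$ is surjective.
\end{lemma}

\begin{proof}
By (L2), every element of $\cG_n$ is represented by a suspension. The suspension map is given by inserting the trivial flag in the second factor. It is therefore induced by tensoring $\St(W)$ with the map $\Q\to\St(W^*)[n-1]$, in the derived category of $G$-modules, which collapses the cone on the Tits building to its suspension. Let $A$ be the complex of all tuples of nonzero covectors, which resolves $\Q$. By barycentric subdivision, this map is represented by the map $A\to\St(W^*)[n-1]$ which takes an $n$-tuple to its apartment and all other tuples to zero.

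Let $A'\simeq\St(W)[n-1]$ be the complex of tuples of nonzero vectors, modulo those which do not span $W$. Let $E\subset A'\otimes A$ be spanned by the pairs of tuples in which any $k$ of the covectors have nonzero determinant on any $k$ independent vectors, for all $k\le n$. For a fixed tuple of vectors, the allowed tuples of covectors form a resolution of $\Q$, since finitely many of them can be coned off by a general covector. Hence $E\to A'$ is a quasi-isomorphism. The suspension map is thus induced by $E\to M[2n-2]$, whose image lies in $M^{gen}$.
\end{proof}

The next lemma is a variant of the decomposition into Coxeter pairs in \cite{CRR}, and also of the classical decomposition of a simplex into orthoschemes.

\begin{lemma}\label{lem:symm}
Let $[a]\otimes[\alpha]$ be a generic pair. Let $v\in W$ and $w\in W^*$ satisfy $\alpha_j(v)\ne0$ and $w(a_i)\neq0$ for all $i,j$. Then $[a]\otimes[\alpha]$ is a signed sum of elements $[p_1,\dots,p_n]\otimes[bp_1,\dots,bp_n]$, where in each term $b\colon W\to W^*$ is a symmetric isomorphism with $bv=w$.
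\end{lemma}

\begin{proof}
For nonempty index sets $I,J$ of equal size, let $\pi_{I,J}$ be the projection onto $\langle a_I\rangle$ along $\bigcap_{j\in J}\ker\alpha_j$. It exists by genericity. The elements $p_{I,J}=\pi_{I,J}v\in\langle a_I\rangle$ and $q_{I,J}=w\circ\pi_{I,J}\in\langle\alpha_J\rangle$ are nonzero by hypothesis.

The apartment relation lets us replace the entries $a_I$ of a symbol by the signed sum of the $(p_{I,J},a_{I\setminus i})$ over $i\in I$. In the same way we can replace $\alpha_J$ by the signed sum of the $(q_{I,J},\alpha_{J\setminus j})$. Start with $I=J=\{1,\dots,n\}$, make both replacements, and repeat in each term. The result is a signed sum of elements $[p_1,\dots,p_n]\otimes[q_1,\dots,q_n]$, one for each pair of maximal chains $(I_k)$, $(J_k)$. Here $p_k=p_{I_k,J_k}$ and $q_k=q_{I_k,J_k}$.

The projections $\pi_{I_k,J_k}$ have increasing images and decreasing kernels. So they are the partial sums of the projections for a decomposition of $W$ into lines. If $v_k$ and $w_k$ are the components of $v$ and $w$ in this decomposition, then $p_k=v_1+\dots+v_k$ and $q_k=w_1+\dots+w_k$. If some $v_k$ or $w_k$ is zero, the term vanishes. Otherwise $bv_k=w_k$ defines a diagonal, hence symmetric, isomorphism with $bp_k=q_k$ and $bv=w$.
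\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
By Lemma \ref{lem:generic}, an element of $\cG_n$ is represented by a class $\xi=\sum_i c_i\,g_i\otimes y_i$, with $c_i\in\Q$ and each $y_i$ a generic pair. For any nonzero vector $v$, the class $\partial\xi$ is, up to sign,
$$\sum_i c_i\big([g_i^{-1}v]-[v]\big)\otimes y_i.$$
Choose $v$ and a covector $w$ in general position, and write $[g_i^{-1}v]-[v]=([g_i^{-1}v]-[w])-([v]-[w])$. By Lemma \ref{lem:symm}, $\partial\xi$ is a linear combination of elements
$$\big([v']-[w]\big)\otimes[p]\otimes[bp],\qquad b\text{ symmetric},\quad bv'=w.$$

Apply $s$ to such an element, and carry the result from $W^*$ back to $W$ by $b^{-1}$. This exchanges $v'$ and $w$, and multiplies $[p]\otimes[bp]$ by $(-1)^n$. Hence $s\,\partial\xi=-(-1)^n\partial\xi$. By Lemma \ref{lem:kernel}, $s\xi+(-1)^n\xi$ is a sum of products. So $s=-\tau$ acts on $\cG_n$ by $-(-1)^n$, as required.
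\end{proof}

\begin{thebibliography}{KKMMW}

\bibitem[CZ]{CZ} J. Campbell and I. Zakharevich, \emph{Hilbert's third problem and a conjecture of Goncharov}, arXiv:1910.07112.

\bibitem[CRR]{CRR} S. Charlton, D. Radchenko and D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.

\bibitem[Du]{Du} J. L. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, Nankai Tracts in Mathematics 1, World Scientific, 2001.

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, Duke Math. J. 174 (2025), 2927--3046.

\bibitem[G99]{G99} A. B. Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. 12 (1999), 569--618.

\bibitem[G04]{G04} A. B. Goncharov, \emph{Euclidean scissor congruence groups and mixed Tate motives over dual numbers}, arXiv:math/0401354.

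\bibitem[KKMMW]{KKMMW} I. Klang, J. Kuijper, C. Malkiewich, D. Mehrle and T. Wittich, \emph{Higher spherical scissors congruence I: Hopf algebra}, preprint, 2025.

\bibitem[KRS]{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem[NS]{NS} Yu. P. Nesterenko and A. A. Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989), 121--146.

\bibitem[Re]{Re} M. Reeder, \emph{The Steinberg module and the cohomology of arithmetic groups}, J. Algebra 141 (1991), 287--315.

\bibitem[Ro]{Ro} J. Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory}, Topology 31 (1992), 813--845.

\bibitem[Ru]{Ru} D. Rudenko, \emph{On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J. Amer. Math. Soc. 36 (2023), 1003--1060.

\bibitem[Sh]{Sh} K. Shimakawa, \emph{Infinite loop $G$-spaces associated to monoidal $G$-graded categories}, Publ. Res. Inst. Math. Sci. 25 (1989), 239--262.

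\bibitem[So]{So} C. Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique}, Canad. J. Math. 37 (1985), 488--550.

\bibitem[Z]{Z} I. Zakharevich, \emph{Scissors congruence as $K$-theory}, arXiv:1101.3833.

\end{thebibliography}

\end{document}
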